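\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{rema}{Remark}
\newtheorem{lemm}{Lemma}
\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{exem}{Example}
\newenvironment{proof}{\noindent\emph{Proof.} }{\hfill$\square$\medskip}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\ga}{\gamma}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\vol}{\mathrm{vol}}

\title{Lifetime and volume of closed Lagrangian submanifolds of $\R^{2n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $L$ be a closed embedded spin Lagrangian submanifold of $\R^{2n}$, $n\geq 2$, and let $A$ be the infimum of the positive symplectic areas of discs with boundary on $L$. We prove that the level set mean curvature flow of $L$ lives for a time at least $A/(n\pi)$, and at least $A/(2\pi)$ if $L$ is aspherical. Both bounds are sharp in every dimension. We deduce the isoperimetric inequality $\vol(L)\geq (4eA/n)^{n/2}$. Hence, up to a factor $\sqrt{\pi n}$, no such submanifold has less volume than the standard Lagrangian submanifold foliated by $(n-1)$-spheres with the same $A$.
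\end{abstract}

\section*{Introduction}

A simple closed curve of the plane which encloses an area $A$ has length at least $\sqrt{4\pi A}$, and disappears under the curvature flow at time $A/(2\pi)$ (\emph{cf} \cite{GaH,Gra}). In higher dimension the role of the curve is played by a closed connected embedded Lagrangian submanifold $L$ of $\R^{2n}\simeq\C^n$, and that of the enclosed area by the \emph{minimal area}
$$A(L)=\inf\Big\{\int_D\omega \ :\ D \mbox{ a disc with boundary on } L,\ \int_D\omega>0\Big\}.$$
This number is invariant under Hamiltonian deformations, and it is finite by \cite{Gro}. It is positive exactly when the areas of discs form a discrete group, for instance when $L$ is monotone or when $b_1(L)=1$. We ask what becomes of the two facts above.

The critical points of the volume under Hamiltonian deformations are the \emph{Hamiltonian stationary} submanifolds of Oh \cite{Oh}. The simplest ones are the products of round circles and
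$$Q=\{e^{it}x \ :\ t\in\R,\ x\in\S^{n-1}\subset\R^n\},$$
which opens the list of Hamiltonian stationary submanifolds foliated by spheres found by Anciaux, Castro and Romon \cite{ACR}. Oh conjectured that products of circles minimize volume in their Hamiltonian class. For $n\geq3$ this fails for most radii \cite{IO} and is open for equal radii; a proof of the analogous conjecture in $\C P^2$ has just been proposed in \cite{LMY}. For an arbitrary $L$, Viterbo \cite{V3} bounded the displacement energy in terms of the volume, which together with \cite{Ch} gives
$$A(L)\leq C_n\,\vol(L)^{2/n}$$
with an explicit, non optimal constant. As for the mean curvature flow of $L$, it may become singular long before it disappears. We therefore use the level set flow of Ambrosio and Soner \cite{AmS}, and call its extinction time the \emph{lifetime} $T(L)$.

\bigskip

We shall prove that, if $n\geq2$ and $L$ is spin (this includes orientability), then
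$$T(L)\geq\frac{A(L)}{n\pi}\qquad\mbox{and}\qquad \vol(L)\geq\Big(\frac{4e}{n}\,A(L)\Big)^{n/2}$$
(Theorems \ref{life} and \ref{iso}). Nothing else is assumed on the topology, on the Maslov class or on the isotopy class of $L$. The first inequality is sharp in every dimension, and the extremal examples are foliated by $(n-1)$-spheres. The second one misses the volume of $Q$ by a factor at most $\sqrt{\pi n}$, so the best constant $C_n$ for spin submanifolds is asymptotic to $n/(4e)$. We do not know whether this factor can be removed, and we do not prove Oh's conjecture. If $L$ is moreover aspherical, the number $n$ in the two denominators may be replaced by $2$, which is again sharp for the lifetime. Without the spin condition both inequalities hold with $2n+1$ in the denominators.

The link between the flow and the minimal area is the Lagrangian angle. Along a Hamiltonian orbit, the angle of a transported Lagrangian plane turns at a rate equal to the trace of the Hessian on that plane, and the same trace governs the mean curvature flow. So the flow can decrease the action of an orbit only at a rate bounded by its index. It remains to find orbits with a large ratio of action to index. We get them from $\S^1$-equivariant Floer homology with coefficients in $\F_p$, letting the prime $p$ tend to infinity.

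Several ingredients have a history. The study of $L$ through equivariant critical values and nearby periodic orbits goes back to Viterbo \cite{V1}. Upper bounds for $A(L)$ in balls and toric domains were obtained for tori in \cite{CiM,Pe} and for aspherical submanifolds in \cite{FL}. Our use of the degree $-2$ operator follows the Lusternik--Schnirelmann theory of \cite{GG}. The different behaviour of equivariant loop space homology in characteristic zero and $p$ is known from \cite{Go,ACF}. Colding and Minicozzi \cite{CoM} followed another min-max value along the flow of convex hypersurfaces, and obtained upper bounds for the lifetime.

\bigskip

Section 1 introduces barriers and relates them to the Lagrangian angle. In Section 2 we bound some critical values of the action from below, using a topological lemma proved in the Appendix. Section 3 compares the minimal area with the length of a barrier (Theorem \ref{main}). The lifetime is treated in Section 4 and the volume in Section 5.

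\section{Barriers and the Lagrangian angle}

On $\C^n$, $n\geq2$, we set $\lambda=\frac12\sum(x_j\,dy_j-y_j\,dx_j)$ and $\omega=d\lambda$. If $\Pi$ is a real $n$-plane and $M$ a symmetric bilinear form, $\tr_\Pi M$ is the trace of the restriction of $M$ to $\Pi$.

A \emph{barrier of length $T$} for $L$ is a smooth function $g(z,s)$ on $\C^n\times[0,T]$ such that
\begin{itemize}
\item[(B1)] $\pa_s g\leq\tr_\Pi D^2g$ everywhere, for every Lagrangian plane $\Pi$;
\item[(B2)] $g(\cdot,0)<0$ on $L$;
\item[(B3)] for some $c>0$, we have $g\geq c$ at $s=T$, and also outside a compact set.
\end{itemize}

\begin{exem}\em
If $L$ lies in the closed ball of radius $R$ and $T>R^2/(2n)$, then $g=|z|^2+2ns-R^2-\eps$ is a barrier of length $T$ for small $\eps>0$.
\end{exem}

The vector field of a Hamiltonian $H$ is $X_H=i\nabla H$. By an \emph{orbit} we mean a $1$-periodic orbit $\ga$ of $X_H$, and its \emph{action} is
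$$\mathcal A_H(\ga)=\int_\ga\lambda-\int_0^1H(\ga(t))\,dt .$$
Let $\Pi(t)$, $t\geq0$, be the image of a Lagrangian plane under the linearized flow along $\ga$. Its Lagrangian angle $\beta(t)$ is defined by $e^{i\beta}=\det_\C(v_1,\dots,v_n)$, where $(v_j)$ is an orthonormal basis of $\Pi(t)$. As the linearized equation is $\dot v=i\,D^2H\,v$, we have
\begin{equation}\label{angle}
\dot\beta=\tr_{\Pi(t)}D^2H .
\end{equation}
The number $(\beta(k)-\beta(0))/\pi$ and the Conley--Zehnder index of the $k$-th iterate of $\ga$ differ by an amount bounded in terms of $n$, since both are that close to the Maslov index of the path $\Pi(t)$ (\emph{cf} \cite{RS}). So the \emph{mean index} of $\ga$ is
$$\hat\mu(\ga)=\lim_{k\to\infty}\frac{\beta(k)-\beta(0)}{\pi k},$$
whatever the initial plane. Recall from \cite{SZ} that $\hat\mu$ depends continuously on the linearized flow, and that $|\hat\mu-\mu_{CZ}|\leq n$ for a nondegenerate orbit.

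\begin{lemm}\label{rot}
Let $g$ satisfy {\rm(B1)}, let $\chi:\R\to\R$ be smooth and nondecreasing, and set $H_s=\chi(g(\cdot,s))$. Then every orbit $\ga$ of $H_s$ satisfies
$$\int_0^1\pa_sH_s(\ga(t))\,dt\leq\pi\hat\mu(\ga).$$
\end{lemm}

\begin{proof}
We have $D^2H_s=\chi'D^2g+\chi''dg\otimes dg$. If $\ga$ is not constant, we choose $\Pi(0)$ containing $X_{H_s}$. Then $\Pi(t)$ contains $X_{H_s}$ for all $t$ and, being Lagrangian, lies in $\ker dH_s=\ker dg$. If $\ga$ is constant, either $dg=0$, or $\chi'=0$ and then $\chi''=0$ by monotonicity. In all cases the term $\chi''dg\otimes dg$ vanishes on $\Pi(t)$, so (\ref{angle}) gives
$$\dot\beta=\chi'\,\tr_{\Pi(t)}D^2g\geq\chi'\,\pa_sg=\pa_sH_s .$$
We integrate over $[0,k]$, divide by $k$ and let $k\to\infty$.
\end{proof}

\section{Floer homology near a Lagrangian submanifold}

Our results are empty if $A(L)=0$, so we assume from now on that $A:=A(L)>0$. Then $\lambda|_L=A\,d\tau$ for a map $\tau:L\to\R/\Z$. We denote by $\Lambda$ the free loop space of $L$, and by $\Lambda_m$ the set of loops along which $\tau$ has degree $m$, that is, which enclose the area $mA$.

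\subsection{The results we shall use}

A function $H$ on $\C^n$ is \emph{admissible} if it equals $\pi\kappa|z|^2+\mathrm{Const}$ outside a compact set, with a slope $\kappa>0$ which is not an integer. Fix a field $\F$. We write $HF^{(a,b)}_*(H)$ for the $\S^1$-equivariant Floer homology of $H$ in the action window $(a,b)$, and $HF^{<b}_*(H)$ if $a=-\infty$. The ends of windows are always taken outside the set of actions of orbits, which is closed and has measure zero. We refer to \cite{V2,BO,GG,GuH} for the construction, and we use the following properties.

\begin{itemize}
\item[(F1)] There is an operator $u$ of degree $-2$. It commutes with the exact triangles attached to $a<b<c$ and with the continuation maps $HF^{(a,b)}(H)\to HF^{(a,b)}(H')$, defined for $H\leq H'$. Adding a constant to $H$ subtracts it from all actions.

\item[(F2)] The group $HF^{(a,b)}(H)$ is the homology of a complex generated by symbols $\ga\,u^{-k}$, $k\geq0$, of degree $\mu_{CZ}(\ga)+2k$, where $\ga$ is an orbit with action in $(a,b)$ of an arbitrarily small perturbation of $H$, nondegenerate in this window. Consequently, if $HF_d^{(a,b)}(H)\neq0$, then $H$ has an orbit with action in $(a,b)$ and $\hat\mu\leq d+n$.

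\item[(F3)] The unfiltered group $HF_*(H)$ vanishes in degrees less than $n(2\lfloor\kappa\rfloor+1)$. If $D^2H$ is small, then
$$HF_*^{(a,b)}(H)=H^{n-*}\big(\{H<-a\},\{H\leq-b\}\big)\otimes\F[u^{-1}].$$
\end{itemize}
The same groups exist on $T^*L$, for Hamiltonians which at infinity are affine functions of the norm $|\xi|$ of the covector. Their direct limit as the slope tends to infinity is $SH^{\S^1}_*(T^*L)$. We need Viterbo's theorem in its equivariant form (\cite{V2,Zh}; see \cite{AbS,Ab} for the underlying isomorphism and for the role of the spin condition):
\begin{itemize}
\item[(F4)] If $L$ is spin, $SH_*^{\S^1}(T^*L)\simeq H_*^{\S^1}(\Lambda;\F)$. The isomorphism respects free homotopy classes, identifies $u$ with the cap product by the generator of $H^2(\C P^\infty)$, and sends the image of $1\otimes u^{-j}\in H^0(L)\otimes\F[u^{-1}]$ to the class $\pm[L]\times[\C P^j]$ of constant loops.
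\end{itemize}
The same statements with $u$ omitted hold for ordinary Floer homology. In that theory (F4) holds for every $L$ when $\F=\F_2$ (\emph{cf} \cite{Ab}).

\bigskip

Let $\delta\in(0,A/2)$ be small. If $\min H>-\delta$, then $H\geq\pi\kappa|z|^2-\eta$ for some $\eta<\delta$ and some small $\kappa$. The elements $1\otimes u^{-j}$ of the Floer homology of the latter function thus give classes
$$e_j\in HF^{<a}_{n+2j}(H),\qquad a\geq\delta,\quad j\geq0,$$
which are preserved by continuation maps and satisfy $u\,e_{j+1}=e_j$. We set
$$a_j(H)=\inf\{a\geq\delta\ :\ e_j=0 \mbox{ in } HF^{<a}(H)\}.$$
By (F1), $a_j$ is $1$-Lipschitz for the uniform norm. Finally we define
$$P^{(a,b)}=\varinjlim HF^{(a,b)}(H),\qquad P^{<b}=\varinjlim HF^{<b}(H),$$
the limits being taken over admissible $H$ with $\min H>-\delta$ and $H<0$ on $L$. These groups inherit the operator $u$, the exact triangles and the classes $e_j$.

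\subsection{Short action windows}

\begin{lemm}\label{local}
Let $L$ be spin and $\delta$ small enough. If $0<b-a\leq2\delta$ and $a,b\notin A\Z$, there is an isomorphism of ungraded $\F[u]$-modules
$$P^{(a,b)}\simeq\left\{\begin{array}{ll} H^{\S^1}(\Lambda_m;\F)&\mbox{if } mA\in(a,b),\ m\in\Z,\\[2pt] 0&\mbox{if }(a,b)\cap A\Z=\emptyset.\end{array}\right.$$
In $P^{(-\delta,\delta)}$, the image of $e_j$ corresponds to $\pm[L]\times[\C P^j]$.
\end{lemm}

\begin{proof}
After rescaling the metric of $L$, we identify a neighbourhood of $L$ with $W=\{|\xi|\leq1\}\subset T^*L$. There $\lambda$ differs from the canonical form by a closed form. So the action of a loop of $W$ lying over $\Lambda_m$ is its canonical action plus $mA$. We use this shifted action on all of $T^*L$.

\medskip
\noindent\textbf{Step 1:} \emph{$\C^n$ may be replaced by $T^*L$.}
On either manifold, call a Hamiltonian \emph{flat} if it equals a constant $C$ on the collar $\{\frac12\leq|\xi|\leq1\}$, and if all its orbits which are not contained in $\{|\xi|<\frac12\}$ have action less than $a$. Flat Hamiltonians are cofinal. Indeed, outside $W$ we may take $C+\psi$, where $\psi$ is a convex radial function which vanishes near $W$ and has the required slope at infinity. The orbits of $\psi$ have bounded action, so it suffices to take $C$ large.

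Fix a compatible almost complex structure on the collar. By the monotonicity lemma for holomorphic curves, there is $\eps_0>0$ such that any curve crossing the collar has area at least $\eps_0$. We require $3\delta<\eps_0$. For flat Hamiltonians, the perturbations needed to define the complex in the window $(a,b)$ may be supported in $\{|\xi|<\frac12\}$. The cylinders which define the differential, the operator $u$ and the monotone continuation maps in this window have both ends in $\{|\xi|<\frac12\}$. They are holomorphic in the collar and have energy less than $3\delta$. Hence they stay in $W$. So the groups and the maps depend only on the restrictions of the Hamiltonians to $W$, and $P^{(a,b)}$ equals the analogous direct limit on $T^*L$.

\medskip
\noindent\textbf{Step 2:} \emph{computation in $T^*L$.}
Another cofinal family on $T^*L$ consists of the convex functions of $|\xi|$ which equal $-\eta$ near the zero section and have slope $\kappa$ for $|\xi|\geq\eps$, where $\kappa\to\infty$ and $\kappa\eps+\eta\to0$. The orbits of such a function lying over $\Lambda_m$ have action in $(mA,mA+\kappa\eps+\eta]$. So eventually the window contains all of them if $mA\in(a,b)$, and none of them otherwise. The first assertion now follows from (F4).

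\medskip
\noindent\textbf{Step 3:} \emph{the classes $e_j$.}
Choose an admissible function $f\geq0$ with small Hessian which vanishes on $L$, increases with $|\xi|$ to a value $\theta>0$ taken on the collar, and is at least $\theta$ outside $W$. We require $2\delta<\theta$. Then $f-\delta/2$ is flat for the window $(-\delta,\delta)$. By (F3) its homology in this window is $H^{n-*}(L)\otimes\F[u^{-1}]$, and $e_j$ is mapped to $1\otimes u^{-j}$. By Step 1 the continuation maps from this group may be computed in $T^*L$, and (F4) gives the last assertion.
\end{proof}

\subsection{Lower bounds for the critical values}

We call an oriented $L$ \emph{essential} if its fundamental class has nonzero image in $H_n(B\pi_1(L);\mathbb Q)$. Tori, and all closed oriented aspherical manifolds, are essential.

\begin{lemm}\label{top}
Let $L$ be oriented.
\begin{description}
\item[a)] On $H^{\S^1}(\Lambda_m;\F)$ we have $m\,u=0$.
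\item[b)] If $L$ is essential, $[L]\times[\C P^0]\neq0$ in $H^{\S^1}(\Lambda_0;\mathbb Q)$.
\item[c)] If $p$ is a large prime and $2j_0=(n-2)(p-1)$, then $[L]\times[\C P^{j_0}]\neq0$ in $H^{\S^1}(\Lambda_0;\F_p)$.
\end{description}
\end{lemm}

The proof is given in the Appendix.

\begin{lemm}\label{lower}
Let $L$ be spin, and let $H$ be admissible, negative on $L$, with $\min H>-\delta$.
\begin{description}
\item[a)] If $\F=\F_p$ with $p$ large and $2j=n(p-1)$, then $a_j(H)\geq(p-1)A$.
\item[b)] If $L$ is essential and $\F=\mathbb Q$, then $a_j(H)\geq jA$ for all $j$.
\end{description}
\end{lemm}

\begin{proof}
Let $j_0$ be as in Lemma \ref{top} in the first case, and $j_0=0$ in the second. We claim that
$$e_{j_0+m}\neq0\quad\mbox{in }P^{<mA+\delta}$$
for $0\leq m\leq p-1$ in the first case, and for all $m\geq0$ in the second. For $m=0$, the image of this class in $P^{(-\delta,\delta)}$ is nonzero by Lemmas \ref{local} and \ref{top}.

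Assume the claim for $m-1$. Cutting $((m-1)A+\delta,\,mA-\delta)$ into short windows, we see from Lemma \ref{local} that $P$ vanishes on it. Hence $e_{j_0+m-1}\neq0$ in $P^{<mA-\delta}$. Consider the exact sequence
$$P^{(mA-\delta,\,mA+\delta)}\stackrel{\pa}{\longrightarrow}P^{<mA-\delta}\longrightarrow P^{<mA+\delta}.$$
As $m$ is invertible in $\F$, the operator $u$ vanishes on the first group by Lemmas \ref{local} and \ref{top}. If $e_{j_0+m}$ vanished in the third group, it would be of the form $\pa x$ in the second one, and there we would have
$$e_{j_0+m-1}=u\,\pa x=\pa(ux)=0,$$
a contradiction. This proves the claim. A class which is nonzero in the direct limit is nonzero for $H$, so $a_{j_0+m}(H)\geq mA$. In the first case we take $m=p-1$, for which $2(j_0+m)=n(p-1)$.
\end{proof}

\section{The minimal area and the length of a barrier}

To state our results in one piece we set
$$\nu(L)=\left\{\begin{array}{ll}2&\mbox{if $L$ is spin and essential,}\\ n&\mbox{if $L$ is spin and not essential,}\\ 2n+1&\mbox{otherwise.}\end{array}\right.$$

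\begin{theo}\label{main}
Let $L$ be a closed connected embedded Lagrangian submanifold of $\R^{2n}$, $n\geq2$. If $L$ has a barrier of length $T$, then $A(L)\leq\nu(L)\,\pi T$.
\end{theo}

The proof compares Lemma \ref{lower} with the following upper bound.

\begin{lemm}\label{upper}
If $L$ has a barrier of length $T$, then for every $j\geq0$ and $\eps>0$ there is an admissible $H$, negative on $L$, with $\min H>-\delta$ and
$$a_j(H)\leq\delta+\big(\pi(2j+2n+1)+\eps\big)T .$$
\end{lemm}

\begin{proof}
Let $g$ be the barrier, and let $c$ and $R$ be such that $g\geq c$ for $s=T$ and for $|z|\geq R$. Choose an admissible radial function $\psi\geq0$ which vanishes for $|z|\leq R+2$ and has slope $\kappa>j+1$. Choose $C>0$ larger than the actions of all orbits of $\psi$. Finally, choose a smooth nondecreasing $\chi\geq-\delta/2$ which is negative on $(-\infty,0)$ and equals $C$ on $[c,\infty)$. We set
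$$H_s=\chi(g(\cdot,s))+\psi,\qquad 0\leq s\leq T.$$
Then $H_0<0$ on $L$. All orbits of $H_T=C+\psi$ have negative action. The orbits of $H_s$ with nonnegative action lie in $\{|z|\leq R\}$, where Lemma \ref{rot} applies.

We now perturb this family slightly in the $C^3$ topology, within $\{|z|\leq R+2\}$, so that it becomes polynomial in $(z,s)$ for $|z|\leq R+1$. We keep the same notation. The set of orbits is compact and $\hat\mu$ is continuous, so a small enough perturbation has the following properties: $H_0<0$ on $L$; $\min H_s>-\delta$; all orbits of $H_T$ have negative action; and each orbit $\ga$ of $H_s$ with action at least $\delta$ lies in $\{|z|<R+1\}$ and satisfies
\begin{equation}\label{speed}
\int_0^1\pa_sH_s(\ga)\,dt\leq\pi\hat\mu(\ga)+\eps .
\end{equation}

Set $a(s)=a_j(H_s)$. By (F3) and the choice of $\kappa$, the class $e_j$ vanishes in the unfiltered homology. So $a$ is finite, hence Lipschitz, and $a(T)=\delta$. If $a(s)>\delta$, the exact triangle shows that $HF_{n+2j+1}(H_s)$ is nonzero in every small window around $a(s)$. By (F2) and compactness, $H_s$ then has an orbit $\ga$ with action $a(s)$ and $\hat\mu(\ga)\leq2j+2n+1$. By (\ref{speed}) this orbit satisfies
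\begin{equation}\label{good}
\mathcal A_{H_s}(\ga)\geq\delta,\qquad\int_0^1\pa_sH_s(\ga)\,dt\leq K:=\pi(2j+2n+1)+\eps .
\end{equation}

The pairs $(s,\ga(0))$ such that $\ga$ is an orbit of $H_s$ satisfying (\ref{good}) form a compact semianalytic set. We decompose it into finitely many connected analytic manifolds, on each of which $s$ is either constant or a submersion. Since orbits are critical points of the action, on each of these manifolds we have
$$d\big(\mathcal A_{H_s}(\ga)\big)=-\Big(\int_0^1\pa_sH_s(\ga)\,dt\Big)\,ds .$$
Thus, apart from finitely many values of $s$, the part of the graph of $a$ lying above $\delta$ is covered by the graphs of countably many smooth functions with derivative at least $-K$. Two Lipschitz functions have the same derivative almost everywhere on the set where they agree. So $a'\geq-K$ almost everywhere on $\{a>\delta\}$, while $a'=0$ almost everywhere on $\{a=\delta\}$. Integrating, we get $a(0)\leq\delta+KT$, and we take $H=H_0$.
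\end{proof}

\noindent\emph{Proof of Theorem \ref{main}.}\\
\emph{First case}: $L$ is spin. With $\F=\F_p$ and $2j=n(p-1)$, Lemmas \ref{lower} and \ref{upper} give
$$(p-1)A\leq\delta+\pi\big(n(p-1)+2n+1\big)T .$$
Dividing by $p-1$ and letting $p\to\infty$, we obtain $A\leq n\pi T$.

\medskip
\noindent\emph{Second case}: $L$ is spin and essential. With $\F=\mathbb Q$ we get $jA\leq\delta+\pi(2j+2n+1)T$ for all $j$, so $A\leq2\pi T$.

\medskip
\noindent\emph{Third case}: $L$ is arbitrary. We use ordinary Floer homology over $\F_2$ and the single class $e_0$. Lemmas \ref{local} and \ref{upper} hold with the same proofs. The class $[L]$ is nonzero in $H_n(\Lambda_0;\F_2)$, because evaluation at $0$ retracts $\Lambda_0$ onto $L$. So $e_0\neq0$ in $P^{<\delta}\simeq P^{<A-\delta}$, and $A-\delta\leq\delta+\pi(2n+1)T$. We conclude by letting $\delta\to0$.\hfill$\square$

\section{Application to the mean curvature flow}

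For $q\neq0$ and a symmetric form $M$ we set
$$F(q,M)=\min_{\Pi\perp q}\tr_\Pi M,\qquad F_0(M)=\min_\Pi\tr_\Pi M,$$
where $\Pi$ runs over real $n$-planes. The function $F_0$ is the lower semicontinuous extension of $F$ to $q=0$. Let $v$ be the bounded uniformly continuous viscosity solution of
\begin{equation}\label{level}
\pa_sv=F(Dv,D^2v),\qquad v(\cdot,0)=\min(\mathrm{dist}(\cdot,L),1).
\end{equation}
The \emph{level set flow} of $L$ is $\Gamma_s=\{v(\cdot,s)=0\}$. It agrees with the smooth mean curvature flow as long as the latter exists and is embedded (\emph{cf} \cite{AmS}). The lifetime of $L$ is $T(L)=\sup\{s:\Gamma_s\neq\emptyset\}$. Comparison with shrinking balls shows that $T(L)\leq R^2/(2n)$ when $L$ lies in a ball of radius $R$.

\begin{theo}\label{life}
Every closed connected embedded Lagrangian submanifold $L$ of $\R^{2n}$, $n\geq2$, satisfies
$$T(L)\geq\frac{A(L)}{\nu(L)\,\pi}.$$
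\end{theo}

\begin{proof}
By Theorem \ref{main}, it suffices to build a barrier of length $T$ when $\Gamma_T=\emptyset$. Let $w$ be the bounded uniformly continuous viscosity solution of
\begin{equation}\label{relaxed}
\pa_sw=F_0(D^2w)
\end{equation}
with the same initial value as $v$ (see \cite{CIL} for the general theory). We have $0\leq w\leq1$.

We first show that $\{w(\cdot,s)=0\}\subset\Gamma_s$. The functions $1-e^{-kw}$ are supersolutions of (\ref{relaxed}), being concave increasing functions of $w$. So is their increasing limit as $k\to\infty$, the indicator function $I$ of the open set $\{w>0\}$. Let a smooth function $\phi$ touch $I$ from below at a point where $I=0$. For every $k>0$, the function $\phi+k\phi^2$ also touches $I$ from below near this point. So at this point
$$\pa_s\phi\geq F_0(D^2\phi+2k\,D\phi\otimes D\phi).$$
If $D\phi\neq0$, the right hand side tends to $F(D\phi,D^2\phi)$ as $k\to\infty$. Near the points where $I=1$ the function $I$ is constant. Hence $I$ is a supersolution of (\ref{level}), and the comparison theorem of \cite{AmS} gives $v\leq I$, as required.

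It follows that $w(\cdot,T)>0$ everywhere. Moreover, if $\mathrm{dist}(z_0,L)\geq r+1$, comparison gives $w(z,s)\geq1-(|z-z_0|^2+2ns)/r^2$. So $w\to1$ at infinity, uniformly for bounded $s$. There is therefore $c>0$ such that $w\geq3c$ at $s=T$ and outside a compact subset of $\C^n\times[0,T+1]$.

For each plane $\Pi$, the function $w$ is a subsolution of $\pa_sw=\tr_\Pi D^2w$. This equation is linear with constant coefficients, so its subsolutions are stable under convolution with a nonnegative kernel. Let $\tilde w$ be a smooth average of small translates $w(z+z',s+s')$, $s'>0$, such that $|\tilde w-w|<c$. Then $g=\tilde w-c$ is a barrier of length $T$.
\end{proof}

The next examples show that the values $\nu=n$ and $\nu=2$ cannot be lowered in any dimension. The first two are centered submanifolds foliated by spheres in the sense of \cite{ACR}.

\begin{exem}\em
On $Q$ we have $\lambda=dt/2$, and $(t,x)$ is identified with $(t+\pi,-x)$. So $A(Q)=\pi/2$ and $\vol(Q)=\pi\,\vol(\S^{n-1})$. The submanifold $Q$ shrinks homothetically and $T(Q)=1/(2n)=A(Q)/(n\pi)$. For even $n$ it is diffeomorphic to $\S^1\times\S^{n-1}$, hence spin.
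\end{exem}

\begin{exem}\label{half}\em
Let $\ga$ be a simple closed curve in the open upper half of the unit disc. Then $L_\ga=\{\ga(t)x:x\in\S^{n-1}\}$ is an embedded Lagrangian $\S^1\times\S^{n-1}$ for every $n$, and $A(L_\ga)$ is the area enclosed by $\ga$. We have $T(L_\ga)\leq1/(2n)$. When $\ga$ is convex and tends to the boundary of the half disc, $A(L_\ga)\to\pi/2$ and $\vol(L_\ga)\to(\pi+2/n)\,\vol(\S^{n-1})$.
\end{exem}

\begin{exem}\em
The product of $n$ unit circles has $A=\pi$ and lifetime $1/2$.
\end{exem}

\begin{rema}\em
Positive characteristic is really needed. If $L=\S^1\times\S^{n-1}$ with $n\geq3$, all the classes $[L]\times[\C P^j]$ vanish over $\mathbb Q$. Otherwise the proofs above would apply with $\nu=2$, in contradiction with Example \ref{half}.
\end{rema}

\section{The isoperimetric inequality}

\subsection{Gaussian barriers}

\begin{theo}\label{iso}
Every closed connected embedded Lagrangian submanifold $L$ of $\R^{2n}$, $n\geq2$, satisfies
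$$\vol(L)\geq\Big(\frac{4e}{\nu(L)}\,A(L)\Big)^{n/2}.$$
\end{theo}

\begin{proof}
By Theorem \ref{main}, it suffices to build a barrier of length $T$ whenever $\vol(L)<(4\pi eT)^{n/2}$. Define $\eta>0$ by $e^{4\eta}\,\vol(L)=(4\pi eT)^{n/2}$.

Let $\Phi(z,s)=(4\pi s)^{-n/2}e^{-|z|^2/4s}$ be the kernel of Huisken's monotonicity formula \cite{Hu}. If $z^\Pi$ is the projection of $z$ on an $n$-plane $\Pi$, then
\begin{equation}\label{huisken}
\pa_s\Phi-\tr_\Pi D^2\Phi=\frac{|z|^2-|z^\Pi|^2}{4s^2}\,\Phi\geq0 .
\end{equation}
Choose $R$ such that $L\subset\{|z|<R\}$. For $|\zeta|\leq R+1$ and $\sigma>0$ we set
$$G_\zeta(z,s)=\int_L\Phi(z-x,s+\sigma)\,e^{|x-\zeta|^2/4T}\,d\vol(x),$$
$$g_\zeta(z,s)=-\log G_\zeta(z,s)+\frac{|z-\zeta|^2+2ns}{4T}-2\eta .$$
The function $-\log G_\zeta$ satisfies (B1), by (\ref{huisken}) and because $-\log$ is convex and decreasing. The second term satisfies (B1) with equality. So $g_\zeta$ satisfies (B1).

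Now let $\sigma\to0$. Since $L$ is a closed embedded $n$-dimensional submanifold, $G_\zeta(z,0)$ tends to $e^{|z-\zeta|^2/4T}$ uniformly in $z\in L$ and in $\zeta$. On the other hand $G_\zeta(\zeta,T)$ tends to $(4\pi T)^{-n/2}\vol(L)$ uniformly in $\zeta$. In other words, $g_\zeta(\cdot,0)\to-2\eta$ on $L$ and $g_\zeta(\zeta,T)\to2\eta$. We fix $\sigma$ so that, for all $\zeta$,
$$g_\zeta(\cdot,0)<-\eta\ \mbox{ on }L,\qquad g_\zeta(\zeta,T)>\eta .$$

By compactness, there are finitely many of these functions, say $g_1,\dots,g_N$, such that the sets $\{g_i(\cdot,T)>\eta\}$ cover the ball $\{|z|\leq R+1\}$. We add $g_0=|z|^2+2ns-R^2$. Then $\max_ig_i$ satisfies (B2) and (B3). The function
$$g=\frac1k\log\sum_{i=0}^Ne^{kg_i}$$
lies between $\max_ig_i$ and $\max_ig_i+k^{-1}\log(N+1)$, so it satisfies (B2) and (B3) for large $k$. It is a smooth convex function of $(g_0,\dots,g_N)$, increasing in each variable, so it also satisfies (B1).
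\end{proof}

\begin{rema}\em
The inequality fails for immersions. Covering $Q$ $k$ times in the direction of $t$ multiplies both the volume and the periods of $\lambda$ by $k$, which violates it for $n\geq3$ and $k$ large.
\end{rema}

\subsection{Comparison with the Hamiltonian stationary examples}

By Stirling's inequality $\Gamma(x)\geq\sqrt{2\pi/x}\,(x/e)^x$, we have
$$\vol(Q)\,\Big(\frac{4e}{n}\,A(Q)\Big)^{-n/2}=\frac{2\pi}{\Gamma(n/2)}\Big(\frac{n}{2e}\Big)^{n/2}\leq\sqrt{\pi n}.$$
For the submanifolds of Example \ref{half}, the same ratio tends to a limit less than $2\sqrt{\pi n}$. A product of $n$ circles of area $A$ has volume $(4\pi A)^{n/2}$. Theorem \ref{iso} therefore gives:

\begin{coro}
Let $n\geq2$ and let $L$ be a closed connected embedded spin Lagrangian submanifold of $\R^{2n}$.
\begin{itemize}
\item If $A(L)=A(Q)$, then $\vol(L)\geq\vol(Q)/\sqrt{\pi n}$.
\item The least constant $C_n$ such that $A(L)\leq C_n\,\vol(L)^{2/n}$ for all such $L$ satisfies
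$$(4\pi n)^{-1/n}\,\frac{n}{4e}\leq C_n\leq\frac{n}{4e}.$$
In particular $C_n/n$ tends to $1/(4e)$.
\item If $L$ is a torus with $A(L)=\pi$, for instance a Hamiltonian deformation of the product of $n$ unit circles, then its volume is at least $(e/2\pi)^{n/2}$ times the volume of that product.
\end{itemize}
\end{coro}

\section*{Appendix: equivariant homology of loop spaces (proof of Lemma \ref{top})}

\textbf{a)} For $\ga\in\Lambda_m$, lift $\tau\circ\ga$ to a function $\tilde\tau:\R\to\R$ and set
$$\bar\tau(\ga)=\int_0^1\big(\tilde\tau(t)-mt\big)\,dt\ \in\R/\Z .$$
The integrand is $1$-periodic, so $\bar\tau(\ga(\cdot+t_0))=\bar\tau(\ga)+mt_0$. Thus $e^{2\pi i\bar\tau}$ trivializes the $m$-th power of the tautological line bundle over the Borel construction of $\Lambda_m$. The Euler class of that power is $\pm m\,u$, which therefore vanishes.

\medskip
In the rest of the proof we work on the component $\Lambda_c\subset\Lambda_0$ of contractible loops.

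\medskip
\noindent\textbf{b)} Let $B=B\pi_1(L)$. The inclusion of the constant loops into the space of contractible loops of $B$ is equivariant, and it is a weak homotopy equivalence because $B$ is aspherical. So the classifying map induces a map $H^{\S^1}_*(\Lambda_c)\to H_*(B\times\C P^\infty)$. The image of $[L]\times[\C P^0]$ is nonzero by assumption.

\medskip
\noindent\textbf{c)} We use a variant of Steenrod's construction of the reduced powers, in which the evaluation points are allowed to move.

Choose an embedded loop $\ell\subset L$ along which $\tau$ has degree $d\neq0$, and an odd prime $p>|d|$. As $L$ is oriented, $\ell$ has a neighbourhood $\ell\times\R^{n-1}$. Let $f:L\to\R^{n-1}\cup\{\infty\}$ be the second projection on this neighbourhood and $\infty$ elsewhere. The pull-back $\alpha\in H^{n-1}(L)$ of the generator of the cohomology of this sphere is Poincar\'e dual to $\ell$, so
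$$\langle[d\tau]\cup\alpha,[L]\rangle=\pm d .$$

Let $G=\Z/p\subset\S^1$. All coefficients are now in $\F_p$. The cohomology of $BG$ is generated by $u$ and by a class $\upsilon$ of degree one. We set
$$V=\Big\{w\in\R^{G}:\sum w_i=0\Big\},\qquad D=\Big\{w\in V: w_{i+1}-w_i\geq-\frac1p\ \mbox{ for all }i\in G\Big\},$$
and $E=(\R^{n-1})^{G}$. The group $G$ acts on $V$ and $E$ by shifting the indices, preserving orientations since $p$ is odd. The set $D$ is an invariant simplex with $0$ in its interior. As $V$ is a sum of $(p-1)/2$ nontrivial plane rotations, its Euler class $e(V)$ is a nonzero multiple of $u^{(p-1)/2}$.

Fix a unit vector $\mathbf e\in\R^{n-1}$, and define $\Psi:\Lambda_c\times D\to E\cup\{\infty\}$ by
$$\Psi(\ga,w)=\Big(f\big(\ga(\tfrac ip+w_i)\big)-w_i\,\mathbf e\Big)_{i\in G},$$
the value being $\infty$ if one of the components is. This map is continuous and $G$-equivariant. If $w\in\pa D$, then $w_{i+1}=w_i-1/p$ for some $i$. The components $i$ and $i+1$ then evaluate $\ga$ at the same point, so they are infinite or differ by $\mathbf e/p$. Hence $\Psi$ does not vanish on $\Lambda_c\times\pa D$. We may therefore pull back the equivariant Thom class $\Theta_E$ of $E$ to $H_G^{(n-1)p}(\Lambda_c\times D,\Lambda_c\times\pa D)$. By the Thom isomorphism for $V$,
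$$\Psi^*\Theta_E=\rho\cup\Theta_V\qquad\mbox{with}\quad\rho\in H_G^{(n-1)p-(p-1)}(\Lambda_c).$$

On constant loops, $\Psi$ is the composition of $f\times\mathrm{Id}$ with the linear map
$$\R^{n-1}\oplus V\to E,\qquad (y,w)\mapsto(y-w_i\,\mathbf e)_i .$$
This linear map is equivariant and injective, and its cokernel is a sum of $n-2$ copies of $V$. It pulls $\Theta_E$ back to the Thom class of its source multiplied by the Euler class of its cokernel. So, in $H^*(L\times BG)$,
$$\rho|_L=\pm\,\alpha\cup e(V)^{n-2},$$
which is a nonzero multiple of $\alpha\cup u^{j_0}$.

On $\Lambda_c$ the map $\bar\tau$ of \textbf{a)} is invariant and extends $\tau$. So $[d\tau]$ extends to a class $\rho'\in H^1_G(\Lambda_c)$. The class $\rho'\cup\rho\cup\upsilon$ takes a nonzero value on $[L]\times[\S^{2j_0+1}/G]$, because $p$ does not divide $d$. Thus this homology class is nonzero in $H^G_*(\Lambda_c)$. Finally, the Borel construction of $\Lambda_c$ for $G$ is a circle bundle over the one for $\S^1$, and the Gysin map of this bundle sends $[L]\times[\C P^{j_0}]$ to $\pm[L]\times[\S^{2j_0+1}/G]$. So $[L]\times[\C P^{j_0}]\neq0$.\hfill$\square$

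\begin{thebibliography}{LMY}

\bibitem[AbS]{AbS} A. Abbondandolo, M. Schwarz, \emph{On the Floer homology of cotangent bundles}, Comm. Pure Appl. Math. 59 (2006); corrigendum, ibid. 67 (2014).

\bibitem[Ab]{Ab} M. Abouzaid, \emph{Symplectic cohomology and Viterbo's theorem}, in: Free loop spaces in geometry and topology, Eur. Math. Soc., 2015.

\bibitem[ACF]{ACF} P. Albers, K. Cieliebak, U. Frauenfelder, \emph{Symplectic Tate homology}, Proc. London Math. Soc. 112 (2016).

\bibitem[AmS]{AmS} L. Ambrosio, H. M. Soner, \emph{Level set approach to mean curvature flow in arbitrary codimension}, J. Differential Geom. 43 (1996).

\bibitem[ACR]{ACR} H. Anciaux, I. Castro, P. Romon, \emph{Lagrangian submanifolds foliated by $(n-1)$-spheres in $\R^{2n}$}, Acta Math. Sin. (Engl. Ser.) 22 (2006).

\bibitem[BO]{BO} F. Bourgeois, A. Oancea, \emph{$S^1$-equivariant symplectic homology and linearized contact homology}, Int. Math. Res. Not. (2017).

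\bibitem[Ch]{Ch} Yu. Chekanov, \emph{Lagrangian intersections, symplectic energy, and areas of holomorphic curves}, Duke Math. J. 95 (1998).

\bibitem[CiM]{CiM} K. Cieliebak, K. Mohnke, \emph{Punctured holomorphic curves and Lagrangian embeddings}, Invent. Math. 212 (2018).

\bibitem[CoM]{CoM} T. Colding, W. Minicozzi, \emph{Width and mean curvature flow}, Geom. Topol. 12 (2008).

\bibitem[CIL]{CIL} M. Crandall, H. Ishii, P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. 27 (1992).

\bibitem[FL]{FL} S. Faisal, Y. Li, \emph{Lagrangian capacity and chain level string topology}, arXiv:2606.20051.

\bibitem[GaH]{GaH} M. Gage, R. Hamilton, \emph{The heat equation shrinking convex plane curves}, J. Differential Geom. 23 (1986).

\bibitem[GG]{GG} V. Ginzburg, B. G\"urel, \emph{Lusternik--Schnirelmann theory and closed Reeb orbits}, Math. Z. 295 (2020).

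\bibitem[Go]{Go} T. Goodwillie, \emph{Cyclic homology, derivations, and the free loopspace}, Topology 24 (1985).

\bibitem[Gra]{Gra} M. Grayson, \emph{The heat equation shrinks embedded plane curves to round points}, J. Differential Geom. 26 (1987).

\bibitem[Gro]{Gro} M. Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985).

\bibitem[GuH]{GuH} J. Gutt, M. Hutchings, \emph{Symplectic capacities from positive $S^1$-equivariant symplectic homology}, Algebr. Geom. Topol. 18 (2018).

\bibitem[Hu]{Hu} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990).

\bibitem[IO]{IO} H. Iriyeh, H. Ono, \emph{Almost all Lagrangian torus orbits in $\C P^n$ are not Hamiltonian volume minimizing}, Ann. Global Anal. Geom. 50 (2016).

\bibitem[LMY]{LMY} Y. Luo, H. Ma, J. Yin, \emph{Oh's volume minimization conjecture for the Clifford torus in $\C P^2$}, arXiv:2612.24946.

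\bibitem[Oh]{Oh} Y.-G. Oh, \emph{Volume minimization of Lagrangian submanifolds under Hamiltonian deformations}, Math. Z. 212 (1993).

\bibitem[Pe]{Pe} M. Pereira, \emph{On the Lagrangian capacity of convex or concave toric domains}, arXiv:2207.11022.

\bibitem[RS]{RS} J. Robbin, D. Salamon, \emph{The Maslov index for paths}, Topology 32 (1993).

\bibitem[SZ]{SZ} D. Salamon, E. Zehnder, \emph{Morse theory for periodic solutions of Hamiltonian systems and the Maslov index}, Comm. Pure Appl. Math. 45 (1992).

\bibitem[V1]{V1} C. Viterbo, \emph{A new obstruction to embedding Lagrangian tori}, Invent. Math. 100 (1990).

\bibitem[V2]{V2} C. Viterbo, \emph{Functors and computations in Floer homology with applications}, Part I, Geom. Funct. Anal. 9 (1999); Part II, arXiv:1805.01316.

\bibitem[V3]{V3} C. Viterbo, \emph{Metric and isoperimetric problems in symplectic geometry}, J. Amer. Math. Soc. 13 (2000).

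\bibitem[Zh]{Zh} J. Zhao, \emph{Periodic symplectic cohomologies and obstructions to exact Lagrangian immersions}, Ph.D. thesis, Columbia University, 2016.

\end{thebibliography}

\end{document}
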